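\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\sd}{\mathsf d}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Growing radial modes for stellar polytropes of index less than $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every isotropic polytrope of index $1/2<n<3/2$ of the gravitational Vlasov--Poisson system has infinitely many exponentially growing radial modes, and that its smooth truncations are nonlinearly unstable. The main tools are weighted estimates for radial oscillatory integrals and a monotonicity theorem for the period of the orbits.
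\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the stability of the polytropic equilibria of the gravitational Vlasov--Poisson system in $\R^3\times\R^3$:
\be
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,\qquad \Delta U=\rho_f:=\int f\,dv .
\label{VP}
\ee
Let $-1<\nu<7/2$ and $n=\nu+3/2$. The radial solution of $-\Delta\psi=\psi_+^n$, $\psi(0)=1$, vanishes at a finite radius $R$, and for a suitable $c_\nu>0$ the function
\be
f_0=c_\nu\,\eps^\nu\,1_{\{\eps>0\}},\qquad \eps=\psi(x)-\tfrac12|v|^2,
\label{poly}
\ee
is a steady state with density $\psi_+^n$ (see \cite{BFH}). It is called the polytrope of index $n$. The linearization of (\ref{VP}) at $f_0$ is
\be
\partial_tg+\T g=\nabla_v\cdot(f_0\nabla\phi),\qquad \Delta\phi=\rho_g,\qquad
\T=v\cdot\nabla_x+\nabla\psi\cdot\nabla_v .
\label{LVP}
\ee
Our main result is the following.

\begin{thm}
\label{main}
Let $1/2<n<3/2$ and $\tau_0=\int_0^R(2\psi)^{-1/2}dr$. Then (\ref{LVP}) has infinitely many spherically symmetric growing modes $e^{-i\omega t}(g,\phi)$, in the sense of Definition \ref{def-mode}. Among any two consecutive large integers there is one, $k$, for which such a mode exists with
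$$\omega=\frac{k\pi}{\tau_0}+O(k^{-1/3}),\qquad \im\omega>0 .$$
\end{thm}

These polytropes are unbounded at the edge of their support, but the instability survives smoothing. Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $h>0$ let $F_h(e)=c_\nu e^\nu\vartheta(e/h)$, and let $f_h=F_h(\psi_h-|v|^2/2)\in C_c^\infty$ be the steady state with $-\Delta\psi_h=\rho_{f_h}$, $\psi_h(0)=1$.

\begin{thm}
\label{smooth}
Let $1/2<n<3/2$. For every small $h$ there is $c>0$ with the following property. There are spherically symmetric data $0\le f(0)\in C_c^\infty$, arbitrarily close to $f_h$ in any given $H^s$ norm, for which the solution of (\ref{VP}) satisfies
$$\sup_{t>0}\|\rho_{f(t)}-\rho_{f_h}\|_{L^1}\ge c .$$
\end{thm}

To put these results in context, we recall what is known. By the work of V. A. Antonov \cite{A} and of J. P. Doremus, M. R. Feix and G. Baumann \cite{DFB}, isotropic steady states that decrease with the particle energy are linearly stable. For polytropes this means $n>3/2$. Nonlinear stability was proved for $3/2<n<5$ by Y. Guo and G. Rein \cite{GR}, and for general decreasing models by M. Lemou, F. M\'ehats and P. Rapha\"el \cite{LMR}.

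For $n<3/2$ the distribution function increases with the energy, and none of these theorems applies. M. H\'enon \cite{H73} tested these models numerically in 1973, and so did J. Barnes, J. Goodman and P. Hut \cite{BGH}. They found instabilities in anisotropic models, whereas the isotropic polytropes appeared to be stable, apart from signs of an oscillatory instability in the limiting case $n=1/2$; see the survey \cite[Section 6.1]{Me}. Theorem \ref{main} shows that all the polytropes with $1/2<n<3/2$ are in fact unstable, so that Antonov's value $n=3/2$ is the exact threshold. Our modes have high frequency and grow slowly, which may explain why they were not observed.

\medskip

Few rigorous results are available for non-monotone models. Y. Guo and Z. Lin \cite{GL} gave a sufficient condition for the existence of a non-oscillating growing mode. Z. Wang, Y. Guo, Z. Lin and P. Zhang \cite{WGLZ} checked it by numerical integration for two specially designed profiles, one of them isotropic. As far as we know, Theorems \ref{main} and \ref{smooth} are the first proofs of linear and nonlinear radial instability of an isotropic equilibrium of (\ref{VP}) that need no numerical computation.

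\medskip

We reduce (\ref{LVP}) to an equation $m=M(\omega)m$ for the perturbed mass function, in the space $L^2(r^{-2}dr)$. This reduction is due to S. D. Mathur \cite{Ma}, and was developed for decreasing models by M. Had\v zi\'c, G. Rein and C. Straub \cite{HRS} and by M. Kunze \cite{K}. It is known from \cite{HRS,HRSS} that a sharp edge of the steady state can create an eigenvalue below the lowest orbital frequency. Here the edge creates an approximate mode just below each high multiple $k\pi/\tau_0$ of that frequency. This mode resonates with the $(k-1)$-th harmonic of slightly more bound stars, and since $f_0$ increases with the energy, the resonance makes it grow. A related destabilization, for dipole modes, was found numerically by M. D. Weinberg \cite{W}.

The difficulty is that there are of the order of $k$ other resonances on the edge, where $\nabla f_0$ is not integrable, and they may have the damping sign. We control them with the weighted estimates of Section \ref{sec-est}. There we also prove that the radial period decreases with the angular momentum, a property observed numerically by C. Straub \cite{St} for a range of polytropes with $n>3/2$. Section \ref{sec-abs} contains an abstract theorem that produces a non-real eigenvalue. Its hypotheses are verified in Section \ref{sec-proof}, and Theorem \ref{smooth} is deduced in Section \ref{sec-smooth}.

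\medskip

From now on $-1<\nu<0$, and we fix
$$\delta=\frac{1+\nu}{8},\qquad \max(1/2,-\nu)<\alpha<1 .$$
The letter $k$ denotes a large integer, and $\lambda=k\pi/\tau_0$. The constants $c$, $C$ and those implicit in $\lesssim$, $\asymp$ do not depend on $k$.

\section{Weighted estimates along the orbits}
\label{sec-est}

Following \cite{H59}, we use the variable $y=r^2=|x|^2$. On $[0,R^2]$ put
$$V(y)=-2y\psi,\qquad \rho=\psi^n,\qquad \mu=-\frac{\psi_r}{r}=\frac1{r^3}\int_0^r\rho(s)s^2ds .$$
Then $V''=(\rho+\mu)/2\asymp1$, the function $V$ is smooth on $[0,R^2)$, and $|V'''|\lesssim(R^2-y)^{-(1-n)_+}$. Along the flow of $\T$ the quantities $\eps$ and $\ell=L^2=|x\times v|^2$ are constant, and
$$\dot y^2=4Q(y),\qquad Q(y)=-V(y)-2\eps y-\ell .$$
Let $\ell_c(\eps)$ be the maximum of $-V-2\eps y$, attained at $y_c(\eps)\le y_c(0)<R^2$. The orbits in the support of $f_0$ are labelled by
$$z=(\eps,\ell)\in Z=\{0\le\eps\le1,\ 0\le\ell\le\ell_c(\eps)\},$$
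and we write $B=(\ell_c-\ell)^{1/2}$. If $y_-\le y_+$ are the zeros of $Q$, then
\be
Q\asymp(y-y_-)(y_+-y),\qquad y_+-y_-\asymp B,\qquad y_-\ge\ell/2 .
\label{Q}
\ee
For $r\in I_z=(\sqrt{y_-},\sqrt{y_+})$, the time since the pericenter is
$$t=t_z(r)=\frac12\int_{y_-}^{r^2}Q^{-1/2}dy .$$
Its final value $\tau(z)\asymp1$ is half the radial period. We set $\sigma(z)=\tau_0-\tau(z)$, so that $\sigma(0,0)=0$. Derivatives in $z$ are taken at fixed $r$.

\begin{lemma}
\label{reg}
We have $\tau\in C^2(Z)$. The function $B\sqrt Q\,\nabla_zt$ is bounded and has bounded variation on $I_z$, uniformly in $z$. For $z$ near $(0,0)$ we also have $t\lesssim r$ and $|\partial_\eps t|\lesssim y/\sqrt Q$.
\end{lemma}

\begin{proof}
Define $Y(\eps,\eta)$, increasing in $\eta$, by $V(Y)+2\eps Y+\ell_c=\eta^2$, and let $\eta(\eps,y)$ be the inverse function. The function $Y$ is $C^2$, it is smooth where $Y<R^2$, and its third derivatives are $O((R^2-Y)^{-(1-n)_+})$. With $\eta=-B\cos\theta$ we have $\sqrt Q=B\sin\theta$ and
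\be
t=\frac12\int_0^\theta Y_\eta(\eps,-B\cos\theta')\,d\theta' .
\label{tform}
\ee
The value $\theta=\pi$ gives $\tau$. For small $B$ it is smooth and even in $B$, hence smooth in $z$. For $B\ge c$ we have $R^2-Y\gtrsim(\pi-\theta')^2$, and since $n>1/2$ we may differentiate twice under the integral. Next,
$$B^2\sin\theta\,\nabla_z\theta=B\nabla_z\eta+\tfrac12\cos\theta\,\nabla_z(B^2).$$
Hence, by (\ref{tform}), $B^2\sin\theta\,\nabla_zt$ is a uniformly bounded and Lipschitz function of $\theta$.

The last statement is now clear for $y\ge y_c(0)/2$. For smaller $y$ we have $Q'\ge c$ and $t=\int_0^{\sqrt Q}ds/Q'(Q^{-1}(s^2))$, with a smooth integrand. It remains to use $\partial_\eps Q=-2y$ and $Q\le2y$.
\end{proof}

\begin{thm}
\label{mono}
We have $\partial_\ell\sigma\ge c$ on $Z$, and $\partial_\eps\sigma(\eps,0)\ge c$ for $0\le\eps\le1$. In particular, $\sigma\asymp\eps+\ell$.
\end{thm}

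The monotonicity along $\ell=0$ is known \cite[Chapter 3]{K}. For the first inequality we use a variant of the criterion of R. Schaaf \cite{Sch}, whose condition is $\Lambda'<0$ in the notation below.

\begin{proof}
Let $q=1/V''$, $D=r\,d/dr$ and $\varsigma=Dq/q$. The homology variables $\su=\rho/\mu$, $\sv=-D\rho/\rho$ and $\sd=3-\su$ are positive for $0<r<R$, and satisfy
$$D\su=\su(\sd-\sv),\qquad D\sv=\sv\Big(2-\sd+\frac{\sv}{n}\Big),\qquad
\varsigma=\frac{\su\sv+\sd}{1+\su}=3+\frac{\su(\sv-4)}{1+\su}.$$
For $X=5\sd-3\sv$ we get $DX=(\sv/5-\su)X-3(1/n-1/5)\sv^2$. Thus $r^3\mu\rho^{1/5}X$ decreases from $0$, and $\sd\le3\sv/5$. It follows that $\varsigma\le\sv$ and $D\sv\ge2\sv$. So $\sv$ increases from $0$ to $\infty$, and equals $4$ at a single point $y_1$. Since $\sv\sim ny/3$ at $y=0$ and $\varsigma\ge3$ for $y\ge y_1$, we also have $q'=\varsigma q/2y\ge c$, that is, $V'''\le-c$.

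Consider $\Lambda=V'+3/q'$. A computation gives
$$\Lambda'=-\frac{3D\varsigma+2\varsigma(\varsigma-3)}{q\varsigma^2}
=-\frac{\su\,\big[3(1+\su)D\sv-(4-\sv)(5\sd+3\sv-2\sd\sv)\big]}{q\varsigma^2(1+\su)^2}.$$
For $\sv\le4$ the bracket is at least $6\sv(4-3\sv/5)-6\sv(4-\sv)=12\sv^2/5$. Hence $\Lambda'\le-c$ on $[0,y_1]$. For $y\ge y_1$ we have $\Lambda\le V'+2y/q$, with equality at $y_1$, and $(V'+2y/q)'=(3-\varsigma)/q\le0$. So $\Lambda\le\Lambda(y_1)$ there. Finally, $V'=\psi(\sv/n-2)$ and $V'(y_c)=-2\eps\le0$, whence $y_c<y_1$. Altogether,
\be
\Lambda'(y_c)<0,\qquad (y-y_c)\big(\Lambda(y_c)-\Lambda(y)\big)>0\quad\hbox{for }y\ne y_c .
\label{Lam}
\ee

Fix $\eps$, and put $W=V+2\eps y+\ell_c$, $p=W'$, $a=q'(y_c)/3$ and $S=(p^2-ap^3)q-2W$. Then $Y_{\eta\eta}=2(p^2-2WV'')/p^3$, and therefore
$$Y_{\eta\eta}-2a=\frac{2S}{qp^3},\qquad S(y_c)=0,\qquad S'=aq'p^2\big(\Lambda(y_c)-\Lambda(y)\big).$$
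By (\ref{Lam}), $S>0$ for $y\ne y_c$, and $S\asymp(y-y_c)^4$ near $y_c$. So $(Y_{\eta\eta}-2a)/\eta$ is positive, also at $\eta=0$. By (\ref{tform}),
$$\partial_\ell\sigma=\frac14\int_0^\pi\cos^2\theta\;\frac{Y_{\eta\eta}-2a}{\eta}\Big|_{\eta=-B\cos\theta}\,d\theta>0,$$
and the first inequality follows by compactness.

For $\ell=0$ we have $\tau=\frac12\int_0^1\big(s(1-s)V[0,sy_+,y_+]\big)^{-1/2}ds$, where $V[\cdot,\cdot,\cdot]$ is the second divided difference. The second inequality follows, because $V'''\le-c$ and $dy_+/d\eps=-2/\mu$.
\end{proof}

We shall work in the weighted space $H=L^2((0,\infty),r^{-2}dr)$. Its norm and the operator norm are denoted by $\|\cdot\|$, and the Hilbert--Schmidt norm by $\|\cdot\|_{HS}$. Kernels are taken with respect to $r^{-2}dr$. By (\ref{Q}), the measure of $I_z$ is $O(1/L)$. For $1\le j\le k$ we set
$$\chi_z^j=\sin(j\pi t_z/\tau(z))\,1_{I_z},\qquad \chi_\ell=\chi^k_{(0,\ell)} .$$
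The following theorem says that waves with different angular momenta are almost orthogonal in $H$.

\begin{thm}
\label{osc}
Let $z=(\eps,\ell)\in Z$, $0\le\ell'<\ell$, $\ell'\le1/k$ and $|\omega-\lambda|\le C$. For every interval $I\subset I_z$,
$$\Big|\int_Ie^{\pm i\omega t_z}\chi_{\ell'}\frac{dr}{r^2}\Big|
+LB\,\Big|\int_Ie^{\pm i\omega t_z}\,\nabla_zt_z\,\chi_{\ell'}\frac{dr}{r^2}\Big|\lesssim\frac1{k(\ell-\ell')} .$$
\end{thm}

\begin{proof}
Let $w=\sqrt Q/r$ be the radial speed of the orbit $z$, and let $\tilde w$, $\tilde t$ correspond to the orbit $(0,\ell')$. Both speeds are bounded. They are also unimodal, because $(w^2)_r=2r^{-3}(\ell-r^4\mu)$ and $r^4\mu$ increases. For the phases $\varphi=t\pm\tilde t$ we have $\varphi_r=1/w\pm1/\tilde w$, and so
$$\frac{dr}{r^2}=\frac{w\tilde w(\tilde w\mp w)}{2\eps r^2+\ell-\ell'}\,d\varphi .$$
An integration by parts gives, for any amplitude $a$,
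$$\Big|\int_Ie^{\pm i\lambda\varphi}a\,\frac{dr}{r^2}\Big|\lesssim\frac{\sup|wa|+\operatorname{Var}(wa)}{k(\ell-\ell')} .$$
The frequencies $\omega$ and $k\pi/\tau(0,\ell')$ differ from $\lambda$ by $O(1)$, so the remaining exponential factors have bounded variation. This proves the first estimate. For the second, $w\nabla_zt=(B\sqrt Q\,\nabla_zt)/(Br)$ has size and variation $O(1/(LB))$, by Lemma \ref{reg}.
\end{proof}

The derivatives of the waves with respect to $z$ just fail to belong to $H$, so we use H\"older estimates. If $u_s$, $0\le s\le e$, are functions on a measure space with $|u_s|\le p$ and $|\partial_su_s|\le pk\gamma_s$, then
\be
\|u_e-u_0\|_{L^2}\lesssim p\,(ke)^\alpha\sup_s\Big(\int\gamma_s^{2\alpha}\Big)^{1/2}.
\label{hol}
\ee
This follows from $|u_e-u_0|^2\le(2p)^{2-2\alpha}|u_e-u_0|^{2\alpha}$ and Minkowski's inequality in $L^{2\alpha}$. We apply it to functions and kernels that are continuous in $z$, are $C^1$ in $z$ while their arguments lie in $I_z$, and vanish otherwise. By Lemma \ref{reg}, the relevant weights on $I_z$ are
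$$\gamma=B^{-1}(Q^{-1/2}+L^{-1}),\qquad \tilde\gamma=y\,Q^{-1/2}.$$
For $\eps\le1/2$ one of $L$, $B$ is bounded below. Since $1/2<\alpha<1$, (\ref{Q}) gives
\be
\int_{I_z}\gamma^{2\alpha}\frac{dr}{r^2}\lesssim\frac1{L\,(LB^2)^{2\alpha}}\quad(\eps\le1/2),\qquad
\int_{I_z}\tilde\gamma^{2\alpha}\frac{dr}{r^2}\lesssim1\quad(z\hbox{ near }0).
\label{gam}
\ee

\begin{lemma}
\label{waves}
For $z=(\eps,\ell)$ and $\ell'=L'^2$ small,
\begin{enumerate}
\item[(a)] $\|\chi_z^k\|^2\lesssim\min(k,1/L)$ and $\|\chi_0\|^2\asymp k$;
\item[(b)] $\|\chi_z^k-\chi_\ell\|\lesssim(k\eps)^\alpha$ and $\|\chi_z^k-\chi_z^{k-1}\|\lesssim1$;
\item[(c)] $\|\chi_\ell-\chi_{\ell'}\|\lesssim\sqrt k\,(k|L-L'|)^{\alpha-1/2}$.
\end{enumerate}
Moreover, for all $m\in H$,
\be
\int_0^{1/k}|\langle m,\chi_\ell\rangle|^2d\ell\lesssim\frac{\log k}{k}\|m\|^2 .
\label{gram}
\ee
\end{lemma}

\begin{proof}
Part (a) and the second half of (b) follow from $t\lesssim r$, and from $t\asymp r$ when $z=0$. The first half of (b) follows from (\ref{hol}) and (\ref{gam}), since $|\partial_\eps\chi_z^k|\lesssim k\tilde\gamma$. In the same way, $|\nabla_z\chi_z^k|\lesssim k\gamma$ gives $\|\chi_\ell-\chi_{\ell'}\|\lesssim L^{-1/2}(k|L-L'|)^\alpha$ for $L/2\le L'\le L$. This proves (c) in that case, and a dyadic summation gives the general case. Finally, $|\langle\chi_\ell,\chi_{\ell'}\rangle|\lesssim\min(k,(k|\ell-\ell'|)^{-1})$ by Theorem \ref{osc}, and (\ref{gram}) follows from Schur's test.
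\end{proof}

\section{An abstract instability theorem}
\label{sec-abs}

Consider the operators
\be
A(\zeta)=\int b(\ell)\,(\zeta+s(\ell))^{\nu-1}\chi_\ell\otimes\chi_\ell\,d\ell,\qquad\re\zeta>0,
\label{A}
\ee
where $(\chi\otimes\chi)m=\langle m,\chi\rangle\chi$. In this section the $\chi_\ell$ may be any vectors of a Hilbert space, and we only require $b,s\ge0$ and $\int b\|\chi_\ell\|^2d\ell<\infty$. Assume that $\|A(\xi)\|\to\infty$ as $\xi\downarrow0$. Then
$$\I=\{\xi>0:\ 1/2\le\|A(\xi)\|\le4\}$$
is a compact interval $[\xi_-,\xi_+]$. Fix $0<u_*<1$. For $\xi\in\I$ and $|u|\le1$ we write
$$\zeta=\xi(1-iu),\qquad \zeta_*=\xi\big(1-i\max(u,u_*)\big).$$
Let $E(\zeta_*)$ be Hilbert--Schmidt operators that depend continuously on $\zeta_*$ in that norm.

\begin{defn}
A unit vector $m$ is a \emph{trial vector} at $(\xi,u)$ if $m=A(\zeta)m+\theta E(\zeta_*)m$ for some $\theta\in[0,1]$.
\end{defn}

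\begin{thm}
\label{abstract}
Suppose that for some $K>0$ and $0<\beta\le1$:
\begin{enumerate}
\item[$(A_1)$] For $\xi\in\I$ we have $\tr A(\xi)\le K$, and $-\xi\langle A'(\xi)m,m\rangle\ge\beta$ for all unit vectors with $\langle A(\xi)m,m\rangle\ge1/2$.
\item[$(A_2)$] Every trial vector satisfies $\|E(\zeta_*)m\|\le10^{-3}\beta^2/K$.
\item[$(A_3)$] Every trial vector with $u\le u_*$ satisfies $\im\langle E(\zeta_*)m,m\rangle<-8u_*$.
\end{enumerate}
Then $1$ is an eigenvalue of $A(\zeta)+E(\zeta)$ for some $\xi\in\I$ and $u_*<u<1$.
\end{thm}

\begin{proof}
Elementary estimates for the function $(\zeta+s)^{\nu-1}$ give
\be
\|A(\zeta)-A(\xi)\|\le8|u|,\qquad
\frac1u\im\langle A(\zeta)m,m\rangle\ge-\frac\xi4\langle A'(\xi)m,m\rangle\ge0 .
\label{elem}
\ee
Let $m$ be a trial vector and $e=10^{-3}\beta^2/K$. Since $K\ge4$, condition $(A_2)$ implies
\be
\langle A(\xi)m,m\rangle\ge|\langle A(\zeta)m,m\rangle|\ge1-e\ge1/2 .
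\label{half}
\ee
Also $|\im\langle A(\zeta)m,m\rangle|\le e$. Thus $(A_1)$ and (\ref{elem}) yield
\be
|u|\le4e/\beta<1,\qquad\|m-A(\xi)m\|\le33e/\beta<1/2 .
\label{near}
\ee
So there are no trial vectors with $|u|=1$ or with $\xi=\xi_+$.

On $[\xi_-,\sqrt2\,\xi_-]$ we have $A(\xi)\ge A(\xi_-)/2$, and hence $\|A(\xi)\|\ge2$. The ordered eigenvalues $\mu_j(\xi)$ of $A(\xi)$ are Lipschitz and nonincreasing, and at most $2K$ of them ever exceed $1/2$ on $\I$. By first order perturbation theory and $(A_1)$, we have $\xi\mu_j'\le-\beta$ almost everywhere on $\{\mu_j>1/2\}$. The set where some $\mu_j$ lies within $33e/\beta$ of $1$ therefore has logarithmic measure at most $132Ke/\beta^2<\log\sqrt2$. Choose $\xi_1\in[\xi_-,\sqrt2\,\xi_-]$ outside this set. By (\ref{near}), there are no trial vectors on the boundary of the rectangle $[\xi_1,\xi_+]\times[-1,1]$.

The regularized determinant $\det_2(I-T)$ is an analytic function of the Hilbert--Schmidt operator $T$, and it vanishes exactly when $1$ is an eigenvalue of $T$ \cite[Chapter 9]{Si}. Hence the winding number of $\det_2(I-A(\zeta)-\theta E(\zeta_*))$ along the boundary of the rectangle does not depend on $\theta$. For $\theta=0$ this function is holomorphic in $\zeta$, and it vanishes at the real point where $\|A(\xi)\|=1$. So the winding number is not zero, and there is a trial vector $m$ with $\theta=1$. If $u\le u_*$, then (\ref{elem}) and $(A_3)$ give
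$$0=\im\langle A(\zeta)m,m\rangle+\im\langle E(\zeta_*)m,m\rangle<0,$$
a contradiction. Thus $u>u_*$ and $\zeta_*=\zeta$.
\end{proof}

\section{Proof of the main theorem}
\label{sec-proof}

\subsection{The functional setting}

The derivatives of $f_0$ are not integrable, so perturbations of $f_0$ (even infinitesimal translations) have to be understood as distributions.

\begin{defn}
\label{def-mode}
A \emph{growing mode} is a solution $e^{-i\omega t}(g,\phi)$ of (\ref{LVP}) in the sense of distributions, where $\im\omega>0$, $g$ is a distribution of order at most one supported in $\{\eps\ge0\}$, and $0\ne\nabla\phi\in L^2(\R^3)$.
\end{defn}

Note that $\T g$ makes sense, because $\psi\in C^2$. Let $\Phi_t$ be the flow of $\T$.

\begin{lemma}
\label{flow}
On $\{\eps\ge0\}$ we have $|D\Phi_t|\le C(1+|t|)^4$. The constant depends only on upper bounds for $R$, $V''$, $1/V''$ and $|\mu_y|$.
\end{lemma}

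\begin{proof}
An orbit satisfies $\ddot y=-2V'(y)-4\eps$ and $\ddot x=-\mu x$. Its variations satisfy
$$\ddot y_1+2V''y_1=-4\eps_1,\qquad \ddot x_1+\mu x_1=-\mu_y\,y_1\,x,$$
with $\eps_1$ constant. The left hand sides are Hill operators of period $2\tau\asymp1$. Each has a nonzero solution that is bounded on $\R$, namely $\dot y$ or a component of $x$; if these vanish identically, the coefficient is a positive constant. So the monodromy matrices are uniformly bounded, with eigenvalues of modulus one, and their powers grow at most linearly. Duhamel's formula gives $|y_1|\lesssim(1+|t|)^2$, and then the claim.
\end{proof}

Let $\im\omega>0$. For $\Theta\in C^1(\R^6)$, the function $\Theta^*=\int_0^\infty e^{i\omega t}\Theta\circ\Phi_t\,dt$ is $C^1$ on $\{\eps\ge0\}$. For $m\in H$ let $\phi=-\int_r^\infty m(s)s^{-2}ds$, so that $\|\nabla\phi\|^2_{L^2}=4\pi\|m\|^2$. We define a distribution $g$ and an operator $M(\omega)$ by
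\be
\langle g,\Theta\rangle=-\iint f_0\nabla\phi\cdot\nabla_v\Theta^*,\qquad
4\pi\int_0^\infty(M(\omega)m)\,\theta'\,dr=\iint f_0\nabla\phi\cdot\nabla_v\theta^*,
\label{defM}
\ee
where $\theta\in C_c^\infty(\R^3)$ is radial. By the Cauchy--Schwarz inequality and the invariance of $f_0\,dx\,dv$,
\be
\|M(\omega)\|\lesssim\|\rho_{f_0}\|_\infty\int_0^\infty e^{-t\im\omega}(1+t)^4dt,
\label{Mbound}
\ee
and $M$ is holomorphic. For $r,r'\in I_z$, with $t_<$ and $t_>$ the smaller and the larger of $t_z(r)$, $t_z(r')$, we introduce the kernels
$$N_z(r,r')=\sin(\omega t_<)\,\sin\big(\omega(\tau-t_>)\big),\qquad G_z=\frac{N_z}{\omega\sin\omega\tau}.$$
They are set equal to zero for other $r,r'$, and for $z\notin Z$.

\begin{lemma}
\label{red}
If $m=M(\omega)m\ne0$, then $e^{-i\omega t}(g,\phi)$ is a growing mode. Moreover, with $c_0=2\pi c_\nu|\nu|$, we have in the weak sense
\be
M(\omega)=c_0\int_0^\infty\eps^{\nu-1}\int\big(G_{(0,\ell)}-G_{(\eps,\ell)}\big)\,d\ell\,d\eps .
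\label{Mform}
\ee
\end{lemma}

\begin{proof}
Since $(-i\omega\Theta-\T\Theta)^*=\Theta$, the first equation in (\ref{LVP}) holds. The distribution $g$ is rotation invariant, so it suffices to test the second equation with radial $\theta$. By (\ref{defM}), it reads $m=M(\omega)m$.

We have $f_0=c_\nu|\nu|\int_0^\infty e^{\nu-1}(1_{\{\eps>0\}}-1_{\{\eps>e\}})\,de$. On rotation invariant functions, $dx\,dv=4\pi^2dt\,d\eps\,d\ell$ with $|t|<\tau$. The divergence theorem in $v$ gives
$$\iint_{\{\eps>e\}}\nabla\phi\cdot\nabla_v\theta^*=4\pi^2\int\!\!\int_{-\tau}^{\tau}\dot r\,\phi'(r)\,\theta^*\,dt\,d\ell\,\Big|_{\eps=e}.$$
Only the part $o$ of $\theta^*$ that is odd in $t$ contributes. From $-\partial_t\theta^*-i\omega\theta^*=\theta$ we get $-\ddot o-\omega^2o=\dot r\,\theta'(r)$, with $o(0)=o(\tau)=0$. The Green function of this problem is $G_z$. So the last integral equals $8\pi^2\iint(G_{(e,\ell)}m)\,\theta'\,dr\,d\ell$, which proves (\ref{Mform}).
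\end{proof}

We now introduce the objects of Section \ref{sec-abs}. Write
$$\omega=\frac{k\pi}{\tau_0+\zeta},\qquad\hbox{so that}\qquad k\pi-\omega\tau=\omega(\zeta+\sigma).$$
Let $\ell_2=k^{-1-\delta}$, $s(\ell)=\sigma(0,\ell)\asymp\ell$ and $a(\ell)=\partial_\eps\sigma(0,\ell)\asymp1$. We define $A$ by (\ref{A}), with
$$b(\ell)=\frac{\pi c_0\,a(\ell)^{-\nu}}{\lambda^2\sin\pi|\nu|}\asymp k^{-2}\quad\hbox{for }0<\ell<\ell_2,$$
and $b=0$ otherwise. We take $E=M-A$ and $u_*=k^{-9}$.

We must also avoid a resonance with the outermost circular orbit. Put $\sigma_c=\sigma(0,\ell_c(0))$, and note that $\theta_c=\pi(1-\sigma_c/\tau_0)\in(0,\pi)$ by Theorem \ref{mono}. We only consider integers with
\be
|\sin k\theta_c|\ge\tfrac12\sin\theta_c .
\label{nonres}
\ee
By the addition formula, at least one of any two consecutive integers has this property.

\subsection{The principal part}

\begin{lemma}
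\label{lemA1}
We have $\|A(\xi)\|\to\infty$ as $\xi\downarrow0$, and $(A_1)$ is satisfied with $K=Ck^{1/2}$ and $\beta=k^{-\delta}$. For $\xi\in\I$,
\be
k^{-C}\le\xi\lesssim k^{-4/3},\qquad\int b\,(\xi+s)^{\nu-1}d\ell\lesssim k^{-1/2}.
\label{xi}
\ee
If in addition $\|m\|=1$ and $\langle A(\xi)m,m\rangle\ge1/2$, then
\be
\int_0^{\ell_2}|\langle m,\chi_\ell\rangle|^2d\ell\gtrsim1/k .
\label{lower}
\ee
\end{lemma}

\begin{proof}
By Lemma \ref{waves}, $\langle\chi_\ell,\chi_0\rangle\gtrsim k$ for $\ell\le ck^{-2}$. Testing with $\chi_0$ we find
$$\|A(\xi)\|\gtrsim\frac1k\int_0^{ck^{-2}}(\xi+\ell)^{\nu-1}d\ell,$$
which tends to infinity as $\xi\downarrow0$. For $\xi\in\I$ it follows that one of two cases holds:
$$\hbox{(i)}\ \ \xi\ge k^{-2}\hbox{ and }\xi^{\nu-1}\lesssim k^3;\qquad\qquad
\hbox{(ii)}\ \ \xi\le k^{-2}\hbox{ and }\xi^\nu\lesssim k .$$
In both cases $\xi^\nu\lesssim k^{3/2}$. This gives the lower bound for $\xi$, the bound for the integral in (\ref{xi}), and $\tr A(\xi)\lesssim k^{1/2}$. Using $\|\chi_\ell\|^2\lesssim\ell^{-1/2}$ instead, we get $1/2\le\tr A(\xi)\lesssim k^{-2}\xi^{\nu-1/2}$, and so $\xi\lesssim k^{-4/3}$.

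In case (i) the weight $b(\xi+s)^{\nu-1}$ is $O(k)$, which gives (\ref{lower}). In case (ii) its integral is $O(1/k)$, so $|\langle m,\chi_\ell\rangle|^2\gtrsim k$ for some $\ell<\ell_2$. By Lemma \ref{waves}(c) this persists on an interval of length $ck^{-2}$, and (\ref{lower}) follows again.

Finally, the range $\ell>k^{\delta/2}\xi$ contributes $o(1)$ to $\langle A(\xi)m,m\rangle$. Indeed, its contribution is $O(k^{(\nu-1)\delta/2}\log k)$ in case (i), by (\ref{gram}), and $O(k^{\nu\delta/2})$ in case (ii), since $\|\chi_\ell\|^2\lesssim k$. In the remaining range $\xi/(\xi+s)\gtrsim k^{-\delta/2}$. Hence $-\xi\langle A'(\xi)m,m\rangle\gtrsim k^{-\delta/2}$.
\end{proof}

Let $\sigma_1=\tau_0/(4k)$. We split $M=M_0+M_1$, keeping in (\ref{Mform}) the orbits with $\sigma<\sigma_1$ and $\sigma>\sigma_1$, respectively. The estimates below show that both integrals converge absolutely in the Hilbert--Schmidt norm, and that $E$ is continuous in this norm.

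\begin{lemma}
\label{corner}
For $\re\zeta>0$ and $|\zeta|<k^{-5/4}$, the operator $M_0$ is holomorphic, it is self-adjoint for real $\zeta$, and
$$\|M_0-(\lambda/\omega)^2A(\zeta)\|_{HS}\lesssim k^{-1/2-6\delta}.$$
\end{lemma}

\begin{proof}
The region $\sigma<\sigma_1$ has the form $\ell<\ell_1$, $\eps<\eps_1(\ell)$, with $\ell_1\asymp1/k$ and $\eps_1(\ell)\asymp\ell_1-\ell$. Let $\mathbf 1$ be its indicator function. Observe that
\be
N_z=(-1)^{j+1}\chi_z^j\otimes\chi_z^j\qquad\hbox{when }\omega\tau=j\pi .
\label{rankone}
\ee
In this region we can therefore write
$$G_z=\frac{\chi_z^k\otimes\chi_z^k}{\omega^2(\zeta+\sigma)}+\frac1k\tilde G_z,$$
where the kernel $\tilde G_z$ is holomorphic in the disc $|\omega-\lambda|\le\pi/(2\tau_0)$. On the boundary of the disc $\pi/8\le|k\pi-\omega\tau|\le7\pi/8$. Thus
$$|\tilde G_z|\lesssim1,\qquad|\partial_\eps\tilde G_z|\lesssim k\big(1+\tilde\gamma(r)+\tilde\gamma(r')\big)$$
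there, and also inside, by the maximum principle. By (\ref{hol}), $\|\tilde G_{(\eps,\ell)}-\tilde G_{(0,\ell)}\|_{HS}\lesssim(k\eps)^\alpha/L$. The contribution of $\tilde G$ to $M_0$ is then at most a constant times
$$\frac1k\int_0^{\ell_1}\ell^{-1/2}\big(k^{-\nu}+(\ell_1-\ell)^\nu\big)d\ell\lesssim k^{-3/2-\nu}=k^{-1/2-8\delta}.$$

In the singular term we replace $\chi_z^k$ by $\chi_\ell$. Since $|\zeta+\sigma|\gtrsim\eps+\ell$, Lemma \ref{waves} bounds the error by
$$Ck^{-2}\int_0^{C/k}\!\!\int_0^{C/k}\eps^{\nu-1}\frac{\sqrt k\,(k\eps)^\alpha}{\eps+\ell}\,d\eps\,d\ell\lesssim k^{-3/2-\nu}.$$
What remains is $c_0\omega^{-2}\int_0^{\ell_1}W(\ell)\,\chi_\ell\otimes\chi_\ell\,d\ell$, where
$$W(\ell)=\int_0^\infty\eps^{\nu-1}\Big(\frac1{\zeta+s}-\frac{\mathbf 1}{\zeta+\sigma}\Big)d\eps
=\frac{\pi a^{-\nu}}{\sin\pi|\nu|}(\zeta+s)^{\nu-1}+O\big(\ell^\nu+k(\ell_1-\ell)^\nu\big).$$
Here the main term is the value of the integral when $\mathbf 1/(\zeta+\sigma)$ is replaced by $1/(\zeta+s+a\eps)$. The difference between these two functions is $O(\eps^2/(\eps+\ell)^2)$ for $\eps<\eps_1$, because $\sigma\in C^2$, and it is $O(k)$ for $\eps>\eps_1$. By Lemma \ref{waves}(a), the error in $W$ contributes $O(k^{-3/2-\nu})$. The main term on $\ell_2<\ell<\ell_1$ contributes $O(k^{-2}\ell_2^{\nu-1/2})=O(k^{-1/2-6\delta})$. Holomorphy and self-adjointness are clear from the kernels.
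\end{proof}

Since $\|A(\zeta)\|\le\|A(\re\zeta)\|$ and $\lambda/\omega=1+\zeta/\tau_0$, we obtain from (\ref{xi})
\be
\|M_0-A(\zeta)\|\lesssim k^{-1/2-6\delta}\qquad\hbox{if }\xi\in\I,\ \re\zeta\ge\xi/2,\ |\zeta|\le2\xi .
\label{M0}
\ee

\subsection{The size of the remainder}

In $M_1$ we use $(\eps,\sigma)$ as coordinates, as Theorem \ref{mono} allows. The Jacobian $J=1/\partial_\ell\sigma\asymp1$ is Lipschitz. With $\tau=\tau_0-\sigma$,
\be
M_1=\frac{c_0}{\omega}\int_{\sigma>\sigma_1}\frac{P_\omega(\sigma)}{\sin\omega\tau}\,d\sigma,\qquad
P_\omega(\sigma)=\int_0^\infty\eps^{\nu-1}\big[(JN)(0,\sigma)-(JN)(\eps,\sigma)\big]d\eps,
\label{M1}
\ee
where $JN=0$ if no orbit has these coordinates. Let
$$\eps_\sigma=\sqrt\sigma\,|\sigma_c-\sigma|/k .$$
Note that $\eps_\sigma=o(\min(\sigma,|\sigma_c-\sigma|))$ as $k\to\infty$, uniformly for $\sigma\ge\sigma_1$, and that the level curves of $\sigma$ have bounded slope $d\ell/d\eps$. If $\sigma>\sigma_c$, the level curve lies in $\eps\ge c(\sigma-\sigma_c)\ge\eps_\sigma$. If $\sigma<\sigma_c$, it starts on the edge $\eps=0$, and on its \emph{initial arc} $0\le\eps\le\eps_\sigma$ we have
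\be
\ell\asymp\sigma,\qquad B^2\asymp\sigma_c-\sigma,\qquad LB^2/k\asymp\eps_\sigma .
\label{arc}
\ee

\begin{lemma}
\label{P}
For $|\omega-\lambda|\le2$ and $\sigma_1<\sigma\ne\sigma_c$ we have $P_\omega(\sigma)=P'+P''$, where
$$\|P'\|_{HS}\lesssim\sigma^{-1/2}\eps_\sigma^\nu,\qquad\|P''\|_{HS}\lesssim\sigma^{\nu-1/2},\qquad
\|P'\chi_{\ell'}\|\lesssim\frac{\eps_\sigma^\nu}{k\sigma^{5/4}}\quad(\ell'\le\ell_2).$$
\end{lemma}

\begin{proof}
We always have $\|N_z\|_{HS}\lesssim1/L$. Let $P''$ be the contribution of the orbits with $\ell<\eps$. For them $\eps\asymp\sigma$ and $\ell\asymp\sigma-\sigma(\eps,0)$. By Theorem \ref{mono}, $\int\ell^{-1/2}d\eps\lesssim\sqrt\sigma$ along the curve, which gives the bound for $P''$.

For the other orbits $\ell\asymp\sigma\gg\ell'$. Lemma \ref{reg} gives $|\nabla_zN_z|\lesssim k(\gamma(r)+\gamma(r'))$. Applying Theorem \ref{osc} on each side of $r$, we also get
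$$|N_z\chi_{\ell'}(r)|\lesssim\frac1{k\sigma},\qquad|\nabla_z(N_z\chi_{\ell'})(r)|\lesssim\frac{1}{k\sigma}\,k\gamma(r)\qquad(r\in I_z).$$
No boundary terms appear in the derivative, since $N_z$ vanishes at the ends of $I_z$. By (\ref{hol}), (\ref{gam}) and (\ref{arc}), on the initial arc the bracket in (\ref{M1}) has Hilbert--Schmidt norm $O(\sigma^{-1/2}(\eps/\eps_\sigma)^\alpha)$, and it maps $\chi_{\ell'}$ to a vector of norm $O(k^{-1}\sigma^{-5/4}(\eps/\eps_\sigma)^\alpha)$. For $\eps>\eps_\sigma$ the same bounds hold for each of its two terms, without the last factor. We integrate in $\eps$, using $\alpha>-\nu$.
\end{proof}

From now on $\omega$ is the frequency that corresponds to $\zeta_*$. By (\ref{xi}),
\be
|\omega-\lambda|\lesssim k^{-1/3},\qquad\im\omega\ge k^{-C}.
\label{omega}
\ee
Hence the mean of $1/|\sin\omega\tau|$ over an interval of length $1/k$ is $O(\log k)$. By (\ref{nonres}), $|\sin\omega\tau|\ge c$ when $|\sigma-\sigma_c|\le c/k$. Outside this interval, the bounds of Lemma \ref{P} vary by bounded factors on intervals of length $1/k$. When we integrate them, we may therefore replace $1/|\sin\omega\tau|$ by $\log k$. For the corresponding parts $M_1'$, $M_1''$ of $M_1$, and for $\ell'\le\ell_2$, this gives
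\be
\begin{aligned}
\|M_1'\|_{HS}&\lesssim k^{-1-\nu}\log k\int_{\sigma_1}^{\tau_0}\sigma^{(\nu-1)/2}|\sigma_c-\sigma|^\nu d\sigma\lesssim k^{-8\delta}\log k,\\
\|M_1''\|_{HS}&\lesssim k^{-1}\log k\int_{\sigma_1}^{\tau_0}\sigma^{\nu-1/2}d\sigma\lesssim k^{-1/2-3\delta},\\
\|M_1'\chi_{\ell'}\|&\lesssim k^{-2-\nu}\log k\int_{\sigma_1}^{\tau_0}\sigma^{\nu/2-5/4}|\sigma_c-\sigma|^\nu d\sigma\lesssim k^{-1/4-12\delta}\log k .
\end{aligned}
\label{M1est}
\ee

\begin{lemma}
\label{lemA2}
Condition $(A_2)$ is satisfied. Moreover, every trial vector has the form
\be
m=m_0+m_1,\qquad m_0=\int_0^{\ell_2}\varphi(\ell)\chi_\ell\,d\ell,\qquad
\|\varphi\|_{L^1}\lesssim k^{-1/4},\qquad\|m_1\|\lesssim k^{-1/2-3\delta}.
\label{split}
\ee
\end{lemma}

\begin{proof}
Take $m_0=A(\zeta)m$ and $m_1=\theta Em$, where $E=E(\zeta_*)$. By (\ref{xi}),
$$\|\varphi\|_{L^1}^2\le\langle A(\xi)m,m\rangle\int b\,(\xi+s)^{\nu-1}d\ell\lesssim k^{-1/2}.$$
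Then (\ref{M0}) and (\ref{M1est}) give $\|Em_0\|\lesssim k^{-1/2-3\delta}$ and $\|E\|\le1/2$. Since $\|Em\|\le\|Em_0\|+\|E\|\,\|Em\|$, we get $\|Em\|\lesssim k^{-1/2-3\delta}=o(\beta^2/K)$.
\end{proof}

\subsection{The sign of the resonances}

\begin{lemma}
\label{lemA3}
Condition $(A_3)$ is satisfied. In fact, $\im\langle E(\zeta_*)m,m\rangle\le-ck^{-2-\nu}$ for every trial vector with $u\le u_*$.
\end{lemma}

\begin{proof}
Here $\omega=\omega_1+i\eta$ with $0<\eta\le k^{-9}$. The operator $M_0-A$ is self-adjoint at $\xi$. By (\ref{M0}) and Cauchy's estimate, it contributes $O(u_*)$ to the imaginary part.

We turn to $M_1$. The function $\omega\mapsto\omega^{-1}\langle P_\omega(\sigma)m,m\rangle$ is holomorphic, and real for real $\omega$. By Cauchy's estimate, the bound that Lemma \ref{P} gives for it also holds for its derivative. In view of (\ref{M1est}), changing $\omega$ by $O(\eta^{1/3})$ in this function, in a way that may depend on $\sigma$, changes $\langle M_1m,m\rangle$ by $O(\eta^{1/3})$. We have
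$$\im\frac1{\sin\omega\tau}=-\frac{\cos\omega_1\tau\,\sinh\eta\tau}{\sin^2\omega_1\tau+\sinh^2\eta\tau}.$$
This is $O(\eta^{1/3})$ outside the intervals
$$\Sigma_j=\{\sigma:\ |\omega_1\tau-(k-j)\pi|<\eta^{1/3}\},\qquad1\le j<k .$$
On $\Sigma_j$ we have $\sigma=j\tau_0/k+O(k^{-4/3})$ and $|\sigma-\sigma_c|\gtrsim1/k$. We replace $\omega$ by $\omega_1$ outside these intervals, and by $\omega'=(k-j)\pi/\tau$ on $\Sigma_j$. Using (\ref{rankone}), we obtain
\be
\im\langle M_1m,m\rangle=\sum_j\int_{\Sigma_j}q_j(\sigma)\,d\mu_j(\sigma)+O(k^{-3}).
\label{golden}
\ee
Here $d\mu_j=(c_0/\omega')\,|\im(1/\sin\omega\tau)|\,d\sigma$ is a positive measure of mass $\asymp k^{-2}$, and
$$q_j(\sigma)=\int_0^\infty\eps^{\nu-1}\big[(J|X|^2)(0,\sigma)-(J|X|^2)(\eps,\sigma)\big]d\eps,\qquad
X=\langle m,\chi_z^{k-j}\rangle .$$

If $\sigma>\sigma_c$ there is no edge term, and $q_j\le0$. Let $\sigma<\sigma_c$. We claim that, on the initial arc,
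$$|X|\lesssim p,\qquad|X(\eps,\sigma)-X(0,\sigma)|\lesssim p\,(\eps/\eps_\sigma)^\alpha,\qquad
p=\frac{k^{-1/4}}{k\sigma}+\frac{k^{-1/2-3\delta}}{\sigma^{1/4}} .$$
To see this we use (\ref{split}). Along the arc, $\chi_z^{k-j}=\sin(\omega't_z)1_{I_z}$ with $\omega'$ constant. By Theorem \ref{osc} and (\ref{arc}), the product $\langle\chi_{\ell'},\chi_z^{k-j}\rangle$ is $O(1/(k\sigma))$, and its derivative along the arc is $O(1/(k\sigma\eps_\sigma))$. This takes care of $m_0$. For $m_1$ we use $\|\chi_z^{k-j}\|\lesssim\sigma^{-1/4}$, together with (\ref{hol}), (\ref{gam}) and $|\nabla_z\chi_z^{k-j}|\lesssim k\gamma$.

It follows from the claim that
\be
q_j(\sigma)\le C\eps_\sigma^\nu p^2-\int_{\eps_\sigma}^\infty\eps^{\nu-1}J|X|^2\,d\eps .
\label{qj}
\ee
The first terms are the ones that could produce damping. Their sum over $j$ is at most a constant times
\be
k^{1-\nu}\int_{\sigma_1}^{\sigma_c}\sigma^{\nu/2}(\sigma_c-\sigma)^\nu
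\big(k^{-5/2}\sigma^{-2}+k^{-1-6\delta}\sigma^{-1/2}\big)d\sigma\lesssim k^{-\nu-4\delta}.
\label{bad}
\ee

Of the integrals in (\ref{qj}) we keep only the one with $j=1$, and only the part of the level curve where $\ell<\ell_2$. There $\eps\asymp1/k\gg\eps_\sigma$ and $|d\eps/d\ell|\asymp1$, and Lemma \ref{waves}(b) gives $\|\chi_z^{k-1}-\chi_\ell\|\lesssim1$. By (\ref{half}) and (\ref{lower}), this integral is at least
$$ck^{1-\nu}\Big(\frac12\int_0^{\ell_2}|\langle m,\chi_\ell\rangle|^2d\ell-C\ell_2\Big)\gtrsim k^{-\nu}.$$
It dominates (\ref{bad}), and the lemma follows from (\ref{golden}).
\end{proof}

By Lemmas \ref{lemA1}, \ref{lemA2} and \ref{lemA3}, Theorem \ref{abstract} applies for every large $k$ that satisfies (\ref{nonres}). It provides $m=M(\omega)m\ne0$ with $\omega$ as in (\ref{omega}), and Lemma \ref{red} turns $m$ into a growing mode. This proves Theorem \ref{main}.

\section{Nonlinear instability of the smooth models}
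\label{sec-smooth}

We first show that the modes persist under truncation.

\begin{lemma}
\label{persist}
For small $h$, the linearization of (\ref{VP}) at $f_h$ has a spherically symmetric growing mode with $g\in L^2$.
\end{lemma}

\begin{proof}
The function $s\mapsto\int F_h(s-|v|^2/2)\,dv$ tends to $s_+^n$ locally uniformly, and its derivative is at most $ns^{n-1}$. By the radial equation and the Arzel\`a--Ascoli theorem, $\psi_h\to\psi$ in $C^2_{loc}$, and Lemma \ref{flow} holds for $\psi_h$ with a uniform constant.

Put $\psi_0=\psi$ and $F_0(e)=c_\nu e^\nu1_{\{e>0\}}$. Let $M_{h,h'}$ be the operator (\ref{defM}) built with the potential $\psi_h$ and the profile $F_{h'}$. For $0\le h\le h'$, the density of $F_h-F_{h'}\ge0$ is $O(h'^{1+\nu})$. By (\ref{Mbound}), so is $\|M_{h,h}-M_{h,h'}\|$. For fixed $h'>0$, the computation in Lemma \ref{red} gives $M_{h,h'}=2\pi\iint F_{h'}'(\eps)\,G_z\,d\ell\,d\eps$, with the kernels of $\psi_h$. These kernels are bounded, are supported in $r,r'\ge L/\sqrt2$, and converge almost everywhere as $h\to0$. Thus $M_{h,h'}\to M_{0,h'}$ in the Hilbert--Schmidt norm. We conclude that $M$ and $M_{h,h}$ are compact, and that $M_{h,h}\to M$ in norm, locally uniformly in $\im\omega>0$.

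By (\ref{Mbound}) and the analytic Fredholm theorem, a frequency $\omega_0$ given by Theorem \ref{main} is the center of a disc in the upper half-plane on whose boundary $I-M$ is invertible. Suppose that $I-M_{h,h}$ were invertible in the whole disc for a sequence $h\to0$. The inverses would be uniformly bounded, by the maximum principle, and $I-M(\omega_0)$ would be invertible, which is false. So $f_h$ has a growing mode, and (\ref{defM}) gives $g=\int_0^\infty e^{i\omega t}(\nabla\phi\cdot\nabla_vf_h)\circ\Phi_{-t}\,dt\in L^2$.
\end{proof}

The passage to nonlinear instability follows the method of E. Grenier \cite{Gr}.

\begin{proof}[Proof of Theorem \ref{smooth}]
Fix $h$. In this proof $\eps$, $\T$ and $\Phi_t$ refer to $\psi_h$, and $\phi_g$ is the potential of $g$. Let $X^s$, $s=0,1,\dots$, be the space of spherically symmetric $H^s$ functions supported in $\{\eps\ge h\}$. By Lemma \ref{flow}, Duhamel's formula and induction, all the derivatives of $\Phi_t$ grow polynomially. Hence so does the norm of $e^{-t\T}$ on $X^s$. The operator $\mathcal Kg=\nabla\phi_g\cdot\nabla_vf_h$ maps $X^s$ into $X^{s+1}$, so it is compact on $X^s$.

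We use the following fact \cite[Section IV.2]{EN}: if the generator of a semigroup with growth bound at most $0$ is perturbed by a compact operator, then the new growth bound, if positive, is the real part of an eigenvalue. By Lemma \ref{persist}, the growth bound of $\mathcal L=-\T+\mathcal K$ on $X^0$ is therefore $\kappa=\re\Lambda>0$, for an eigenvalue $\Lambda$ with eigenfunction $g$. The identity $g=(\Lambda+\T)^{-1}\mathcal Kg$ shows that $\rho_g\ne0$ and that $g$ is smooth. In particular, the growth bound is the same on every $X^s$. The identity also shows that $g=F_h'(\eps)w$, where $w$ is smooth on $\{\eps>0\}$, and after a cut-off we may take $w\in C_c^\infty$. We normalize $g$ so that $\re\rho_g\ne0$.

For small $a>0$ take the data $f(0)=F_h(\eps+a\re w)\ge0$. Smooth, compactly supported, spherically symmetric data launch a global classical solution \cite{Ba}. Let $g_1=\re(e^{\Lambda t}g)$, and for $j\ge2$ define
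$$\partial_tg_j=\mathcal Lg_j+\sum_{i=1}^{j-1}\nabla\phi_{g_i}\cdot\nabla_vg_{j-i},\qquad
g_j(0)=F_h^{(j)}(\eps)(\re w)^j/j!\,.$$
Since $\|e^{t\mathcal L}\|_{X^s}\le C_se^{3\kappa t/2}$, induction gives $\|g_j\|_{X^s}\le C_{j,s}e^{j\kappa t}$.

Put $\theta=ae^{\kappa t}$ and $\tilde f=f_h+\sum_{j\le N}a^jg_j$. As long as $\theta$ is below a small constant depending on $N$, we have $\|\nabla_v(\tilde f-f_h)\|_\infty\le1$, and $\tilde f$ solves (\ref{VP}) up to an error $O(\theta^{N+1})$ in $L^1$. The difference $d=f-\tilde f$ is transported by the flow of $f$, with this error and $\nabla\phi_d\cdot\nabla_v\tilde f$ as sources. Therefore
$$\frac{d}{dt}\|d\|_{L^1}\le C_0\|d\|_{L^1}+C_N\theta^{N+1},\qquad\|d(0)\|_{L^1}\le C_Na^{N+1},$$
where $C_0$ does not depend on $N$. We choose $N\ge1$ with $(N+1)\kappa>C_0$, and obtain $\|d\|_{L^1}\lesssim\theta^{N+1}$.

Now fix a small $\theta_0>0$. Take a large $T$ with $e^{iT\im\Lambda}=1$, and let $a=\theta_0e^{-\kappa T}$. Then
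$$\|\rho_{f(T)}-\rho_{f_h}\|_{L^1}\ge\theta_0\|\re\rho_g\|_{L^1}-C\theta_0^2=:c>0,$$
while $f(0)\to f_h$ in every $H^s$ as $T\to\infty$.
\end{proof}

\end{document}
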